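\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\title{The cubic claw bound for strongly regular graphs, the third moment, and the exact order of the Sims--Neumaier theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

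\begin{document}
\maketitle

\begin{abstract}
We prove that a primitive strongly regular graph with smallest eigenvalue $-m$ and second largest eigenvalue $r\ge1000m^3$ is a Steiner graph or a Latin square graph. Every other primitive strongly regular graph therefore has valency $O(m^4)$ and $O(m^6)$ vertices. The earlier claw bounds give the exponents $5$, $6$ and $8$ for these three quantities. The twisted Grassmann graphs of diameter two show that $3$, $4$ and $6$ are best possible.

The third moment of the Euclidean representation defines a commutative product. For large $r$, a fourth-moment inequality makes this product nearly associative, and many products of two vertices are then nearly idempotent. Their level sets force $\mu=O(m^2)$, after which a clique argument recovers the lines of the geometry.
\end{abstract}

\section{Introduction}

A strongly regular graph with parameters $(v,k,\lambda,\mu)$ is a $k$-regular graph on $v$ vertices in which two distinct vertices have $\lambda$ or $\mu$ common neighbours, according as they are adjacent or not. It is primitive if it and its complement are connected. Its eigenvalues are then $k>r>-m$, with $r>0$, and
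\begin{equation}\label{eq:parameters}
 k=\mu+rm,\qquad \lambda=\mu+r-m,\qquad \mu v=(k-r)(k+m).
\end{equation}
Either $r$ and $m$ are integers and $m\ge2$, or the graph is a conference graph, with $r=m-1$ and $v=(2m-1)^2$. We refer to \cite{BVM} for these facts.

For fixed $m$ there are two infinite families. The \emph{Steiner graphs} are the block graphs of the Steiner systems with blocks of size $m$, and have $\mu=m^2$. The \emph{Latin square graphs} are the collinearity graphs of the nets with $m$ parallel classes, and have $\mu=m(m-1)$. We call a primitive strongly regular graph \emph{exceptional} if it belongs to neither family. The theorem of Sims and Neumaier \cite{Neumaier} says that only finitely many exceptional graphs have smallest eigenvalue $-m$. The purpose of this paper is to determine how large they can be, up to absolute constants.

Neumaier's proof has two parts. The first is the \emph{$\mu$-bound} \cite[Thm.~3.1]{Neumaier}: every primitive strongly regular graph with integral smallest eigenvalue $-m\le-2$ satisfies
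\begin{equation}\label{eq:mu-bound}
 \mu\le m^3(2m-3).
\end{equation}
The second is the \emph{claw bound} $r=O(m^2\mu)$ for exceptional graphs, which goes back to Bruck and Bose \cite{Bruck,Bose}. Together they give $r=O(m^6)$ and $v=O(m^{10})$.

Metsch \cite{Metsch} improved the clique method behind the claw bound and obtained $r=O(m^3)$ in the case $\mu=m(m-1)$ of Bruck's completion theorem. Koolen, Lv, Markowsky and Park \cite{KLMP} used his method to prove a claw bound for all $\mu$, with leading term $\frac83m\mu$. With \eqref{eq:mu-bound} this gives $r=O(m^5)$, $k=O(m^6)$ and $v=O(m^8)$, the best general bounds known to us. Much more is known for $m=2$ \cite{Seidel}, and recently for $m=3$ \cite{KG,LY,LWYC}, where semidefinite programming treats the parameter sets one at a time.

Counting claws cannot give a cubic bound when $\mu$ is much larger than $m^2$, because the overlaps of the neighbourhoods are then too large. We show that this range of $\mu$ does not occur when $r$ is a large multiple of $m^3$.

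\begin{maintheorem}\label{thm:cubic}
A primitive strongly regular graph with eigenvalues $k>r>-m$ and
\[
 r\ge1000\,m^3
\]
is a Steiner graph or a Latin square graph.
\end{maintheorem}

This bounds the valency and the number of vertices as well. All three bounds have the correct order, as one sees from the graphs of van Dam and Koolen \cite{vDK}.

\begin{maintheorem}\label{thm:order}
Every exceptional graph with smallest eigenvalue $-m$ satisfies
\[
 r<1000\,m^3,\qquad k<1002\,m^4,\qquad v<10^4\,m^6.
\]
As $m\to\infty$, the largest values of $r$, $k$ and $v$ among the exceptional graphs with smallest eigenvalue at least $-m$ have the exact orders of magnitude $m^3$, $m^4$ and $m^6$.
\end{maintheorem}

Claw bounds are often applied as estimates for the second eigenvalue in terms of $k$ or $v$. For exceptional graphs, Neumaier's bounds give $r/k=O(v^{-1/10})$, and bounds of Metsch's type give $r/k=O(v^{-1/8})$; compare \cite{Pyber,BW}. Here too we obtain the final exponent.

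\begin{maintheorem}\label{thm:eigenvalue}
Every exceptional graph satisfies
\[
 r<6\,k^{3/4},\qquad \frac rk<5\,v^{-1/6}.
\]
Neither exponent can be improved.
\end{maintheorem}

The plan of the proof is taken from H\"ohn's treatment of the generalized hexagon of order $(2,8)$ and the tight Cayley-plane design \cite{Hoehn}. He places the configuration in an eigenspace, controls it by its second and fourth moments, and recovers the Albert product from its third moment. His moments are known exactly, whereas we have only inequalities. The two arguments correspond as follows.
\begin{center}
\small
\renewcommand{\arraystretch}{1.16}
\begin{tabular}{@{}p{0.44\linewidth}@{\hspace{0.05\linewidth}}p{0.48\linewidth}@{}}
\toprule
The $819$-point design & A strongly regular graph with large $r$\\
\midrule
Rank-$26$ idempotent & Idempotent of the eigenvalue $r$\\
Fourth-moment identity & Fourth-moment inequality\\
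Third moment and Albert product & Third moment and Norton product\\
Primitive idempotents & Nearly idempotent vectors, called atoms\\
Generalized hexagon & Steiner system or net\\
\bottomrule
\end{tabular}
\end{center}

Several other ideas are borrowed. The product is the Norton product of Cameron, Goethals and Seidel \cite{CGS}. Proposition~\ref{prop:fourth} is a form of the lower bound for the number of $4$-cliques due to Bondarenko, Prymak and Radchenko \cite{BPR}, who applied it to individual parameter sets. An associative product with an invariant positive form has an orthogonal basis of eigenvectors \cite{BDHR}, and Section~\ref{sec:atoms} can be read as an approximate version of this fact. The new steps are the construction of the atoms and their use to bound $\mu$.

Section~\ref{sec:moments} introduces the product and proves the fourth-moment inequality. Section~\ref{sec:atoms} constructs many nearly orthogonal atoms, and Section~\ref{sec:mu} deduces from them that $\mu\le13m^2$. Section~\ref{sec:geometry} recovers the geometry and proves Theorem~\ref{thm:cubic}. Section~\ref{sec:sharp} treats the examples and proves Theorems~\ref{thm:order} and~\ref{thm:eigenvalue}.

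Apart from the elementary theory of strongly regular graphs and partial geometries, the upper bounds use only \eqref{eq:mu-bound}. The claw bound that we need is proved in full. The lower bounds use the theorem of van Dam and Koolen stated in Section~\ref{sec:sharp}. No step depends on a computer.

\section{Moments and the Norton product}
\label{sec:moments}

Let $\Gamma$ be a primitive strongly regular graph with vertex set $X$ and adjacency matrix $A$, and assume that $m$ is an integer. Write $\Gamma(x)$ for the set of neighbours of $x$. Let $V\subset\R^X$ be the eigenspace of $r$, and put
\[
 n=\dim V,\qquad N=r+m,\qquad p=\frac{k+m}v=\frac\mu{k-r},\qquad h=m(m-1).
\]
The orthogonal projections $E$ and $F$ onto the eigenspaces of $r$ and $-m$ are given by
\begin{equation}\label{eq:idempotents}
 G:=NE=A+mI-pJ,\qquad NF=rI-A+\frac\mu{k+m}J.
\end{equation}
Taking the trace of $G$ gives
\begin{equation}\label{eq:trace}
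 nN=v(m-p).
\end{equation}
The entries of $G$ are $m-p$, $1-p$ and $-p$. Its entrywise square is therefore
\begin{equation}\label{eq:schur}
 G\circ G=(1-2p)G+hI+p(1-p)J.
\end{equation}
Put
\[
 \beta=1-2p+\frac hN,\qquad \gamma=1-p+\frac hN.
\]
By \eqref{eq:schur}, the matrix $G\circ G$ has eigenvalue $N\beta$ on $V$ and eigenvalue $h$ on the image of $F$.

\subsection{The second and third moments}

We give $\R^X$ the inner product
\[
 (a,b)=\frac1N\sum_{x\in X}a(x)b(x),\qquad |a|^2=(a,a).
\]
For operators and tensors on $V$ we use the associated Frobenius norm $\|\cdot\|$, and we identify $a\otimes a$ with the operator $b\mapsto(a,b)a$. Let $g_x\in V$ be the column of $G$ indexed by $x$. Since $G=NE$,
\begin{equation}\label{eq:second}
 (g_x,a)=a(x)\quad(a\in V),\qquad (g_x,g_y)=G_{xy},\qquad
 \sum_xg_x\otimes g_x=N\id_V.
\end{equation}
The third moment of the vectors $g_x$ defines a symmetric trilinear form and a commutative product on $V$:
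\begin{equation}\label{eq:product}
 c(a,b,d)=\frac1N\sum_xa(x)b(x)d(x)=(a*b,d),\qquad
 a*b=\frac1N\sum_xa(x)b(x)g_x.
\end{equation}
We abbreviate $c(a)=c(a,a,a)$. Multiplication by $a$ is the symmetric operator
\begin{equation}\label{eq:mult}
 M_a=\frac1N\sum_xa(x)\,g_x\otimes g_x,
\end{equation}
and we write $M_x$ for $M_{g_x}$.

\begin{lemma}[the multiplication operators]\label{lem:mult}
Assume that $p\le1/2$.
\begin{enumerate}
\item For $a,b\in V$ one has $\tr M_aM_b=\beta(a,b)$.
\item The eigenvalues of $M_x$ lie in $[-p,\gamma]$.
\item If $T$ is a symmetric operator on $V$ and $\widehat T(x)=(g_x,Tg_x)$, then
\[
 |\widehat T|^2\le\beta\|T\|^2+\frac Nv(\tr T)^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Formula \eqref{eq:mult} defines an operator $M_a$ on $V$ for every $a\in\R^X$, and
\[
 \tr M_aM_b=N^{-1}\bigl(a,(G\circ G)b\bigr).
\]
This proves (1).

For $a\in V$, the entries of $G$ give
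\begin{equation}\label{eq:local-form}
 (a,M_xa)=\frac1N\Bigl(m\,a(x)^2+\sum_{y\in\Gamma(x)}a(y)^2\Bigr)-p|a|^2.
\end{equation}
By \eqref{eq:second} we have $a(x)^2\le m|a|^2$. The first term on the right of \eqref{eq:local-form} thus lies between $0$ and $(1+h/N)|a|^2$, which proves (2).

Since $p\le1/2$, we have $h/N\le\beta$. Hence $\|M_a\|^2\le\beta|a|^2$ for every $a\in\R^X$ orthogonal to $\one$. As $(a,\widehat T)=\tr M_aT$, the component of $\widehat T$ orthogonal to $\one$ has squared norm at most $\beta\|T\|^2$. By \eqref{eq:second}, the mean value of $\widehat T$ is $N\tr T/v$. Its constant component therefore has squared norm $(N/v)(\tr T)^2$.
\end{proof}

\subsection{The fourth-moment inequality}

Let $a_1,\dots,a_n$ be an orthonormal basis of $V$, and put
\[
 \Theta=\sum_{i,j}\tr\bigl(M_{a_i}M_{a_j}M_{a_i}M_{a_j}\bigr).
\]
Substitution of \eqref{eq:mult} gives
\begin{equation}\label{eq:theta}
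 \Theta=\frac1{N^4}\sum_{x,y,z,w}G_{xy}G_{xz}G_{xw}G_{yz}G_{yw}G_{zw}
       =\frac1N\sum_x\tr M_x^3.
\end{equation}
Lemma~\ref{lem:mult}(1) is equivalent to $\sum_iM_{a_i}^2=\beta\id_V$. So $2(n\beta^2-\Theta)$ is the sum of the squared norms of the commutators $[M_{a_i},M_{a_j}]$, and it measures how far the product is from being associative.

\begin{proposition}[near associativity]\label{prop:fourth}
One has
\[
 n\beta^2-\Theta\le\frac{n\beta N}v+\frac{3h^2v}{2N^2}.
\]
\end{proposition}

\begin{proof}
For symmetric matrices $U,W$ indexed by $X$, put
\[
 B(U,W)=\sum_{x,y,z,w}U_{xy}W_{zw}G_{xz}G_{xw}G_{yz}G_{yw}.
\]
This bilinear form is symmetric, and $B(E,E)=N^2\Theta$ by \eqref{eq:theta}. Let $f<v$ be the rank of $F$. Consider the three tensors
\[
 \sum_{x,y}F_{xy}\,g_x\otimes g_x\otimes g_y\otimes g_y,\quad
 \sum_{x,y}F_{xy}\,g_x\otimes g_y\otimes g_x\otimes g_y,\quad
 \sum_{x,y}F_{xy}\,g_x\otimes g_y\otimes g_y\otimes g_x.
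\]
Each has squared norm $\tr\bigl((F(G\circ G))^2\bigr)=h^2f$, and any two have inner product $B(F,F)$. The squared norm of their sum is non-negative, so
\begin{equation}\label{eq:BFF}
 B(F,F)\ge-\tfrac12h^2f.
\end{equation}

From the definition and $G^2=NG$ we obtain
\[
 B(I,W)=\tr\bigl(W(G\circ G)^2\bigr),\qquad
 B(J,W)=N^2\tr\bigl(W(G\circ G)\bigr).
\]
Since $E+F=I-J/v$, it follows that
\[
 B(E+F,E)=nN\beta\Bigl(N\beta-\frac{N^2}v\Bigr),\qquad
 B(E+F,F)=fh\Bigl(h-\frac{N^2}v\Bigr)\le h^2f.
\]
The difference of the two left-hand sides is $B(E,E)-B(F,F)$. With \eqref{eq:BFF} this yields
\[
 N^2\Theta\ge nN^2\beta\Bigl(\beta-\frac Nv\Bigr)-\frac32h^2f,
\]
which implies the assertion.
\end{proof}

For the rest of this section, and throughout Sections~\ref{sec:atoms} and~\ref{sec:mu}, we assume that
\begin{equation}\label{eq:standing}
 m\ge8,\qquad r\ge1000\,m^3.
\end{equation}

\begin{lemma}[the numerical estimates]\label{lem:numbers}
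Under \eqref{eq:standing},
\begin{gather*}
 k+m\le1.002\,mN,\qquad \frac{mN}v\le0.0005,\qquad p<0.001,\\
 0.9989\le\beta\le\gamma\le1.0002,\qquad n\beta^2-\Theta\le0.0015\,n.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:mu-bound} we have $\mu<2m^4\le0.002\,mN$. This gives the first estimate, because $k+m=\mu+m(r+1)$. It also gives $p=\mu/(\mu+r(m-1))<1/2$, so $\beta>0$.

The matrix $G\circ G$ has constant positive row sums, and its other eigenvalues $N\beta$ and $h$ are positive. It is the Gram matrix of the symmetric tensors $g_x\otimes g_x$. Hence $v\le n(n+1)/2$, which is the absolute bound. From \eqref{eq:trace} and $vp=k+m\ge N$ we get $n+1\le vm/N$. Therefore
\[
 \frac Nm\le\frac vn\le\frac{n+1}2\le\frac{vm}{2N},
 \qquad\text{so that}\qquad
 \frac Nv\le\frac{m^2}{2N}.
\]
Thus $mN/v\le0.0005$ and $p\le0.000501$. Together with $h/N\le1/8000$, this gives the estimates for $\beta$ and $\gamma$.

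Finally, $v\le nN/(m-1)$ by \eqref{eq:trace}. Proposition~\ref{prop:fourth} now gives
\[
 n\beta^2-\Theta\le\frac{\beta nm^2}{2N}+\frac{3nm^2(m-1)}{2N}
 \le\frac{3nm^3}{2N}\le0.0015\,n.\qedhere
\]
\end{proof}

\section{The products of two vertices yield atoms}
\label{sec:atoms}

For a unit vector $u\in V$, Lemma~\ref{lem:mult}(1) gives
\begin{equation}\label{eq:cubic-max}
 |c(u)|=\bigl|\tr\bigl(M_u(u\otimes u)\bigr)\bigr|\le\sqrt\beta.
\end{equation}
We single out the vectors for which equality nearly holds.

\begin{definition}[atoms]
An \emph{atom} is a unit vector $u\in V$ with $c(u)\ge\sqrt{0.97\beta}$.
\end{definition}

The model is a Steiner graph. There the blocks through a point form a clique, the centred characteristic vector of this clique is nearly idempotent, and the product of two intersecting blocks is close to the vector of their common point. In general we therefore look for atoms among the multiples of the vectors
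\[
 e_{xy}=g_x*g_y=M_xg_y.
\]
We have no useful estimate for an individual $e_{xy}$, but three sums over all ordered pairs will suffice.

\begin{lemma}[three sums]\label{lem:sums}
One has
\begin{align}
 \sum_{x,y}|e_{xy}|^2&=\beta N^2n,\label{eq:sum2}\\
 \sum_{x,y}c(e_{xy})&\ge0.9927\,\beta^2N^2n,\label{eq:sum3}\\
 \sum_{x,y}|e_{xy}|^4&\le1.001\,\beta^2N^2n.\label{eq:sum4}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:second} and Lemma~\ref{lem:mult}(1),
\[
 \sum_y|e_{xy}|^2=N\tr M_x^2,\qquad \tr M_x^2=\beta(m-p).
\]
Summing over $x$ and using \eqref{eq:trace} gives \eqref{eq:sum2}.

The function $y\mapsto|e_{xy}|^2$ is $\widehat T$ for $T=M_x^2$. Lemma~\ref{lem:mult}(2) gives $\|T\|^2\le\gamma^2\tr M_x^2$, and $\tr T\le\beta m$. By Lemma~\ref{lem:mult}(3),
\[
 \sum_y|e_{xy}|^4=N|\widehat T|^2
 \le\beta\Bigl(\gamma^2+\frac{mN}v\Bigr)N\tr M_x^2
 \le1.001\,\beta\sum_y|e_{xy}|^2.
\]
This proves \eqref{eq:sum4}.

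For \eqref{eq:sum3}, fix $x$ and choose the orthonormal basis $a_i$ so that $M_xa_i=\theta_ia_i$. Put $c_{ijl}=c(a_i,a_j,a_l)$. Then $e_{xy}=\sum_i\theta_ia_i(y)a_i$, and \eqref{eq:product} gives
\[
 \sum_yc(e_{xy})=N\sum_{i,j,l}\theta_i\theta_j\theta_l\,c_{ijl}^2.
\]
We use the factorization
\[
 \theta_i^3+\theta_j^3+\theta_l^3-3\theta_i\theta_j\theta_l
 =(\theta_i+\theta_j+\theta_l)
  (\theta_i^2+\theta_j^2+\theta_l^2-\theta_i\theta_j-\theta_i\theta_l-\theta_j\theta_l).
\]
The first factor on the right is at most $3\gamma$, and the second is non-negative. Also $c_{ijl}$ is symmetric in its indices, and $\sum_{j,l}c_{ijl}^2=\beta$ for every $i$. It follows that
\[
 \sum_{i,j,l}\theta_i\theta_j\theta_l\,c_{ijl}^2
 \ge\beta\tr M_x^3
   -3\gamma\Bigl(\beta\tr M_x^2-\sum_l\tr(M_xM_{a_l}M_xM_{a_l})\Bigr).
\]
The right-hand side does not depend on the basis. Now sum over $x$. The three traces sum to $N\Theta$, $Nn\beta$ and $N\Theta$, by \eqref{eq:theta} and \eqref{eq:second}. Hence
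\[
 \sum_{x,y}c(e_{xy})
 \ge N^2\bigl(n\beta^3-(\beta+3\gamma)(n\beta^2-\Theta)\bigr)
 \ge N^2n(\beta^3-0.0061).
\]
Since $\beta\ge0.9989$, the last factor is at least $0.9927\,\beta^2$.
\end{proof}

To count the atoms we need to know that two of them are either close or far apart.

\begin{lemma}[the angle between two atoms]\label{lem:gap}
If $u,u'$ are atoms and $s=(u,u')$, then $|s|\le1/3$ or $s>0.97$.
\end{lemma}

\begin{proof}
Put $a=u+u'$ and $d=u-u'$. These vectors are orthogonal, with squared norms $2(1+s)$ and $2(1-s)$, and
\[
 c(u)+c(u')=\tfrac14\tr\bigl(M_a(a\otimes a+3\,d\otimes d)\bigr).
\]
The Cauchy--Schwarz inequality gives
\[
 3.88\,\beta\le\bigl(c(u)+c(u')\bigr)^2
 \le\tfrac1{16}\beta|a|^2\bigl(|a|^4+9|d|^4\bigr)
 =\beta\,(5-3s-3s^2+5s^3).
\]
The polynomial on the right is convex on $[1/3,\,0.97]$, and is smaller than $3.86$ at both endpoints. So $s$ does not lie in this interval.

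Next write $M_u=c(u)\,u\otimes u+R$. Then $\|R\|^2=\beta-c(u)^2\le0.03\beta$. With $R'$ defined in the same way for $u'$,
\[
 \beta s=\tr M_uM_{u'}
 =c(u)c(u')s^2+\tr RM_{u'}+c(u)\,(u,R'u)
 \ge\beta\bigl(0.97s^2-2\sqrt{0.03}\bigr).
\]
For $s\le-1/3$ the last expression exceeds $-\beta/4$, which is impossible.
\end{proof}

\begin{proposition}[many nearly orthogonal atoms]\label{prop:atoms}
There is a finite set $\mathcal U$ of at least $0.43\,n$ atoms such that $|(u,u')|\le1/3$ for all distinct $u,u'\in\mathcal U$.
\end{proposition}

\begin{proof}
For $e_{xy}\ne0$ put $u_{xy}=e_{xy}/|e_{xy}|$. Then $c(e_{xy})=|e_{xy}|^3c(u_{xy})$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:sums} give
\[
 \sum|e_{xy}|^2c(u_{xy})^2
 \ge\frac{\bigl(\sum c(e_{xy})\bigr)^2}{\sum|e_{xy}|^4}
 \ge0.984\,\beta\sum|e_{xy}|^2.
\]
Give the pair $(x,y)$ the weight $|e_{xy}|^2$. The quantity $1-c(u_{xy})^2/\beta$ is non-negative by \eqref{eq:cubic-max}, and its weighted mean is at most $0.016$. Call the pair \emph{good} if this quantity is at most $0.03$, that is, if one of $\pm u_{xy}$ is an atom. By Markov's inequality and \eqref{eq:sum2}, the good pairs have total weight at least $0.46\,\beta N^2n$.

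Let $\mathcal U$ be a maximal set of atoms whose mutual inner products are at most $1/3$ in absolute value. It is finite by compactness. By maximality and Lemma~\ref{lem:gap}, every atom has inner product greater than $0.97$ with some member of $\mathcal U$. For each unit vector $u\in V$,
\[
 \sum_{x,y}(e_{xy},u)^2=\sum_{x,y}(g_x,M_ug_y)^2=N^2\|M_u\|^2=\beta N^2.
\]
Sum this over $u\in\mathcal U$ and keep only the good pairs. The result is
\[
 |\mathcal U|\,\beta N^2\ge0.97^2\cdot0.46\,\beta N^2n\ge0.43\,\beta N^2n.\qedhere
\]
\end{proof}

\section{The level sets of the atoms bound \texorpdfstring{$\mu$}{mu}}
\label{sec:mu}

We now return from vectors to sets of vertices. For $u\in\mathcal U$, define
\[
 S_u=\{x\in X:(u*u)(x)\ge0.9\},\qquad
 \nu_u(Y)=\frac1N\sum_{y\in Y}u(y)^2\quad(Y\subset X).
\]
Thus $\nu_u$ is a probability measure on $X$, and $(u*u)(x)=(u,M_xu)$. The sets $S_u$ take the place of the lines, although we do not claim that they are cliques.

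\begin{lemma}[the level sets are large]\label{lem:large}
For every $u\in\mathcal U$ one has $|S_u|\ge0.47\,N$.
\end{lemma}

\begin{proof}
The function $u*u$ is at most $\gamma$, by Lemma~\ref{lem:mult}(2). Its mean with respect to $\nu_u$ is
\[
 c(u,u,u*u)=|u*u|^2\ge c(u)^2\ge0.97\beta>0.9689.
\]
Hence $\nu_u(S_u)\ge0.0689/0.1002>0.687$. Lemma~\ref{lem:mult}(3), with $T=u\otimes u$, shows that the pointwise square $u^2$ satisfies $|u^2|^2\le\beta+N/v\le1.001$. By the Cauchy--Schwarz inequality,
\[
 0.687^2\le\nu_u(S_u)^2=(\one_{S_u},u^2)^2\le1.001\,\frac{|S_u|}N.\qedhere
\]
\end{proof}

A large $\mu$ makes $v$ small, and then these sets must overlap. The following is Johnson's counting argument.

\begin{lemma}[overlaps control $\mu$]\label{lem:johnson}
If $|S_u\cap S_{u'}|\le j$ for all distinct $u,u'\in\mathcal U$, then $\mu\le13\,jm^2$.
\end{lemma}

\begin{proof}
Put $b=|\mathcal U|$, and replace each $S_u$ by a subset of size $\sigma=\lceil0.47N\rceil$. By Proposition~\ref{prop:atoms}, \eqref{eq:trace} and $m\ge8$,
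\[
 b\sigma\ge0.43\cdot0.47\,(m-p)v\ge1.6\,v.
\]
If the vertex $x$ lies in $d_x$ of these subsets, then
\[
 \frac{(b\sigma)^2}v\le\sum_xd_x^2\le b\sigma+b^2j.
\]
Consequently
\[
 j\ge\frac{\sigma^2}v\Bigl(1-\frac v{b\sigma}\Bigr)\ge0.082\,\frac{N^2}v.
\]
On the other hand, $\mu v=(k-r)(k+m)\le(1.002\,mN)^2$. The two inequalities give $\mu\le13\,jm^2$.
\end{proof}

We apply this lemma twice. The first bound for the overlaps is geometric and holds whatever the value of $\mu$. It makes $\mu$ small enough for a second, combinatorial bound.

\begin{theorem}[the quadratic bound for $\mu$]\label{thm:mu}
Under \eqref{eq:standing} one has $\mu\le13\,m^2$.
\end{theorem}

\begin{proof}
Let $u,u'\in\mathcal U$ be distinct, and put
\[
 Y=S_u\cap S_{u'},\qquad T=u\otimes u+u'\otimes u'.
\]
Then $\|T\|^2=2+2(u,u')^2\le20/9$ and $\tr T=2$, so that
\begin{equation}\label{eq:T}
 \beta\|T\|^2+\frac Nv(\tr T)^2\le2.23.
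\end{equation}

Suppose that $Y$ is non-empty, and let $z$ be the mean of the vectors $g_x$ with $x\in Y$. The diagonal entries of $G$ are at most $m$, and the others are at most $1$. Thus $|z|^2\le1+m/|Y|$. By the definition of $Y$ we have $\tr M_zT\ge1.8$. Hence
\[
 3.24\le\|M_z\|^2\|T\|^2=\beta|z|^2\|T\|^2\le2.23\Bigl(1+\frac m{|Y|}\Bigr),
\]
and $|Y|\le3m$. This holds for all pairs $u,u'$, so Lemma~\ref{lem:johnson} gives $\mu\le39m^3\le0.039N$. By \eqref{eq:parameters}, any two distinct vertices now have at most
\begin{equation}\label{eq:common}
 \max(\lambda,\mu)\le\mu+N\le1.04\,N
\end{equation}
common neighbours.

Suppose next that $Y$ contains distinct vertices $x,y$, and put $C=\Gamma(x)\cap\Gamma(y)$. Formula \eqref{eq:local-form}, together with $u(x)^2\le m$, gives
\[
 \nu_u(\Gamma(x))\ge0.9-\frac{m^2}N\ge0.899.
\]
The same holds at $y$, so $\nu_u(C)\ge0.798$. Likewise $\nu_{u'}(C)\ge0.798$. Since $\widehat T=u^2+u'^2$, Lemma~\ref{lem:mult}(3) and \eqref{eq:T} give
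\[
 1.596^2\le(\one_C,\widehat T)^2\le2.23\,\frac{|C|}N.
\]
Thus $|C|>1.14\,N$, contrary to \eqref{eq:common}. Hence $|Y|\le1$ for all pairs $u,u'$, and Lemma~\ref{lem:johnson} applies with $j=1$.
\end{proof}

\section{A small \texorpdfstring{$\mu$}{mu} yields the geometry}
\label{sec:geometry}

We drop the assumption \eqref{eq:standing}. The next proposition is known with a better constant \cite{KLMP}, and its construction of the lines follows Bose, Laskar and Metsch \cite{BoseLaskar,Metsch}. With the constant $10$ it has a short proof, which we include.

\begin{proposition}[the linear claw bound]\label{prop:claw}
Let $\Gamma$ be a primitive strongly regular graph with $m$ integral and $r\ge10\,m\mu$. Then $\Gamma$ is a Steiner graph or a Latin square graph.
\end{proposition}

\begin{proof}
We first note that
\begin{quote}
$(*)$\quad $\Gamma(x)$ does not contain $2m$ sets of size greater than $0.6r$ which meet pairwise in at most $\mu$ vertices.
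\end{quote}
Indeed, their union would have more than $1.2rm-m(2m-1)\mu\ge rm+\mu=k$ elements. Since $\lambda>0.9r$, it follows that a coclique in $\Gamma(x)$ has at most $2m-1$ vertices.

Call a maximal clique a \emph{line} if it has more than $0.6r+\mu$ vertices. A vertex outside a maximal clique is non-adjacent to one of its members, and so has at most $\mu$ neighbours in it. In particular, two lines share at most $\mu$ vertices. By $(*)$, the number $\tau_x$ of lines through $x$ is at most $2m-1$. The union of two lines has more than $1.2r+\mu\ge\lambda+2$ vertices, so no edge lies on two lines.

We claim that every edge lies on a line. Let $Z$ be the set of neighbours of $x$ on no line through $x$, and suppose that $Z\ne\varnothing$. Each vertex of $Z$ has at least $\lambda-(2m-1)(\mu-1)$ neighbours in $Z$. Choose a coclique $\{y_1,\dots,y_j\}$ of maximum size in $Z$. The neighbours of $y_1$ in $Z$ that are adjacent to none of $y_2,\dots,y_j$ are pairwise adjacent, since two non-adjacent ones could replace $y_1$. With $x$ and $y_1$ they form a clique of size at least
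\[
 \lambda+2-(4m-3)(\mu-1)=r-4m\mu+3m+4\mu-1>0.6r+\mu.
\]
This clique lies in a line, contrary to $y_1\in Z$. The claim follows.

For any clique $L$, formula \eqref{eq:idempotents} gives
\[
 N\,\one_L^tF\one_L=|L|(r+1)\Bigl(1-\frac{m|L|}{k+m}\Bigr).
\]
Thus $|L|\le1+k/m$, which is Delsarte's bound, and equality holds exactly when $F\one_L=0$. Call a line \emph{full} in the case of equality. Then $\tau_x\ge m$, with equality exactly when all lines through $x$ are full.

Let $D$ be the diagonal matrix with entries $\tau_x-m$, and put $P=\{x:\tau_x>m\}$. We have $\sum_L\one_L\one_L^t=A+mI+D$, where the sum runs over all lines. Therefore
\begin{equation}\label{eq:rank}
 \sum_{L\text{ not full}}(F\one_L)(F\one_L)^t=FDF.
\end{equation}
A line that is not full is contained in $P$. The number of such lines, and hence the rank of the left-hand side, is at most $2m|P|/(0.6r)\le|P|/3$. The right-hand side has the same rank as the principal submatrix of $F$ indexed by $P$. This submatrix has its eigenvalues in $[0,1]$, so its rank is at least its trace, which is at least $|P|r/N\ge10|P|/11$. It follows that $P=\varnothing$.

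All lines are thus full, and every vertex lies on $m$ of them. By \eqref{eq:idempotents}, the equation $F\one_L=0$ says that each vertex outside $L$ has exactly $\alpha=\mu/m$ neighbours on $L$. So $\Gamma$ is the point graph of a partial geometry with parameters
\[
 s=\frac km=r+\alpha,\qquad t=m-1,\qquad 1\le\alpha\le m.
\]
If $\alpha=m$, then any two lines meet, and the dual geometry is a Steiner system. If $\alpha=m-1$, the geometry is a net.

Suppose finally that $m'=m-\alpha\ge2$. The graph on the lines, with disjointness as adjacency, is the complement of the point graph of the dual geometry. It is strongly regular with valency $k'=stm'/\alpha$ and further eigenvalues $s$ and $-m'$. Its parameter $\mu'$ is
\[
 \mu'=k'-sm'=\frac{sm'(m'-1)}\alpha.
\]
Since $0<\mu'<k'$, this graph is primitive. The $\mu$-bound \eqref{eq:mu-bound} gives $s<2\alpha m'^2<2m\mu$, contrary to $s>r\ge10m\mu$.
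\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Since $r\ne m-1$, the graph is not a conference graph, and $m\ge2$ is an integer. If $m\le7$, then $\mu\le77m^2$ by \eqref{eq:mu-bound}. If $m\ge8$, then $\mu\le13m^2$ by Theorem~\ref{thm:mu}. In both cases $r\ge10m\mu$, and Proposition~\ref{prop:claw} applies.
\end{proof}

\section{The twisted Grassmann graphs and the exact order}
\label{sec:sharp}

Let $q$ be a prime power, and let $H$ be a hyperplane of $\F_q^5$. The vertices of the twisted Grassmann graph $\Gamma_q$ are the $3$-dimensional subspaces not contained in $H$ and the $1$-dimensional subspaces of $H$. Two $3$-spaces are adjacent if they meet in dimension $2$, a $3$-space is adjacent to the $1$-spaces it contains, and any two distinct $1$-spaces are adjacent.

Van Dam and Koolen \cite{vDK} proved that $\Gamma_q$ is strongly regular, with the parameters of the Grassmann graph on the $2$-dimensional subspaces of $\F_q^5$. This is the case of diameter two of their theorem. Thus $\Gamma_q$ is primitive, with
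\begin{equation}\label{eq:twisted}
 \begin{gathered}
 m=q+1,\qquad r=q^3+q^2-1,\qquad \mu=(q+1)^2,\\
 k=q(q+1)(q^2+q+1),\qquad v=(q^2+1)(q^4+q^3+q^2+q+1).
 \end{gathered}
\end{equation}
These graphs are known to be non-geometric. The verification that we need is brief.

\begin{lemma}[the examples are exceptional]\label{lem:twisted}
The graph $\Gamma_q$ is neither a Steiner graph nor a Latin square graph.
\end{lemma}

\begin{proof}
In both families every edge lies in a clique of size $1+k/m$, which here is $q^3+q^2+q+1$. Consider a clique containing a $1$-space $U$ and a $3$-space $W$. Its $1$-spaces lie in $W\cap H$, so there are at most $q+1$ of them. Its $3$-spaces contain $U$, and modulo $U$ they give pairwise intersecting lines of $\mathrm{PG}(3,q)$. Such lines are concurrent or coplanar, so there are at most $q^2+q+1$ of them. The clique therefore has at most $q^2+2q+2<q^3+q^2+q+1$ vertices.
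\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The upper bounds are clear for conference graphs, so let $r$ and $m$ be integers. Theorem~\ref{thm:cubic} gives $r+1\le1000m^3$, and Proposition~\ref{prop:claw} gives $r<10m\mu$. Since $\mu<2m^4$, we obtain $k=\mu+rm<1002m^4$. By \eqref{eq:parameters},
\begin{align*}
 v&=\mu+r(m-1)+(r+1)m+\frac r\mu\,(r+1)m(m-1)\\
  &<2002\,m^4+10^4m^5(m-1)<10^4m^6.
\end{align*}

For the lower bounds, let $m\ge3$, and let $q$ be the largest power of $2$ with $q+1\le m$. Then $q>(m-1)/2$. The graph $\Gamma_q$ is exceptional and has smallest eigenvalue at least $-m$. By \eqref{eq:twisted} it has $r>q^3$, $k>q^4$ and $v>q^6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigenvalue}]
We have $rm<k$ by \eqref{eq:parameters}. Theorem~\ref{thm:order} then gives
\[
 r^4<1000\,(rm)^3<1000\,k^3,\qquad
 \frac rk<\frac1m<\Bigl(\frac{10^4}v\Bigr)^{1/6}.
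\]
These imply the stated inequalities. For the graphs $\Gamma_q$, both $r/k^{3/4}$ and $v^{1/6}r/k$ tend to $1$ as $q\to\infty$.
\end{proof}

\begin{remark}[what remains open]
We have not determined the best constant in Theorem~\ref{thm:cubic}; by \eqref{eq:twisted} it is at least $1$. The value $1000$ was chosen to keep the estimates simple, and for small $m$ the earlier bounds are stronger.

The graphs $\Gamma_q$ have the parameters of Steiner graphs. One may also ask for the largest $r$ when $\mu$ is neither $m^2$ nor $m(m-1)$. The collinearity graph of the geometry $E_{6,1}(q)$ is of this kind, with $m=q^3+1$ and $r=q^8+q^7+q^6+q^5+q^4-1$ \cite{BVM}. The exponent for this restricted question therefore lies between $8/3$ and $3$.
\end{remark}

\end{document}
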